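\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\Fuk}{\mathsf{Fuk}}
\newcommand{\MF}{\mathsf{MF}}
\newcommand{\Kos}{\mathsf{Kos}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\fin}{\mathsf{fin}}
\newcommand{\Int}{\mathsf{Int}\,}
\newcommand{\remark}{\medskip\noindent\textbf{Remark: }}

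\title{Homological mirror symmetry for compact toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove homological mirror symmetry for every compact toric symplectic manifold, with arbitrary bulk deformation and with no Fano, monotonicity or Morse assumption. The geometric input is the generation theorem of Abouzaid, Fukaya, Oh, Ohta and Ono. To it we add a computation of the Fukaya algebra of any weakly unobstructed Lagrangian torus in terms of its potential. This computation also answers a question of Tu in its non-archimedean form: over the Novikov field the fibers of a torus fibration generate the mirror category exactly when the singularities of the potential are isolated, while over the Novikov ring generation fails. Finally we show that weak unobstructedness is automatic when the discs of least area define a function with an isolated critical point.
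\end{abstract}

\section{Introduction}

\paragraph{Background.} Let $X$ be a compact toric symplectic manifold of dimension $2n$ with moment polytope $P$. Its mirror is the domain $Y=\val^{-1}(\Int P)\subset(\Lambda^*)^n$ over the Novikov field $\Lambda$, together with a function $W$ counting holomorphic discs bounded by the torus fibers. Kontsevich's conjecture~\cite{Kont} predicts that the Fukaya category of $X$ is equivalent to the category of matrix factorizations of $W$. For general $X$, and with bulk deformations, this statement was put forward by Fukaya, Oh, Ohta and Ono~\cite[Remark 1.1.2]{FOOOmirror}. Our main result, Theorem~\ref{intro:toric}, proves it.

J.~Tu~\cite{Tu} used Koszul duality to embed the category of fibers of a weakly unobstructed torus fibration into a category of matrix factorizations. He proved that the image split generates for toric Fano manifolds of complex dimension at most two, and he expected generation whenever $W$ has isolated singularities. Cho, Hong and Lau~\cite{CHL2} proved this for toric Fano manifolds of any dimension. Together with the work of Evans and Lekili~\cite{EL}, this gives mirror symmetry in the monotone toric case. J.~Smith~\cite{Smith} computed the Fukaya algebra of any monotone torus from its potential. These arguments use the positivity of Maslov indices, which forces quantum corrections to lower cohomological degree.

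Recently Abouzaid, Fukaya, Oh, Ohta and Ono~\cite{AFOOO} proved that the fibers over the critical points of $W$ split generate the Fukaya category of any compact toric manifold. This route to mirror symmetry had been announced long before (see the introduction of~\cite{CHL2}), but in~\cite{AFOOO} the mirror equivalence is left as an expected application. At a nondegenerate critical point the Floer cohomology is a Clifford algebra~\cite{Cho,FOOOmirror}, which is intrinsically formal. What remains is to find the $A_\infty$ structure at a degenerate critical point, when discs of zero or negative Maslov index may be present.

\paragraph{An example.} The Fukaya algebra of a circle has a basis $\bone,e$ with $\bone$ a strict unit. Put $\tau=xe$ and write $\sum_{k\ge1}m_k(\tau,\dots,\tau)=w(x)\bone$. For the equator of a sphere of area one, $w=T^{1/2}(\exp(x)+\exp(-x)-2)$. Inserting $\tau$ in front of the argument of the Floer differential gives an operator $D$ with
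\[ D(\bone)=-x\,e,\qquad D(e)=-\frac{w}{x}\,\bone .\]
This is the Koszul factorization $w=x\cdot(w/x)$.

For a torus of higher dimension $D$ can have components of every odd degree, and we cannot expect to compute them. However the formula $D(\bone)=-\tau$ persists, because it only expresses that $\bone$ is a unit. This formula alone produces a morphism from the Koszul factorization. The morphism is invertible modulo $x$ and positive powers of $T$, and hence it is invertible. Degrees play no role in the argument.

\paragraph{Section~\ref{sec:torus}.} We carry out this argument for a torus with a \emph{chart}, that is, an $n$-parameter family of weak bounding cochains which agrees with $H^1$ to leading order (Definition~\ref{def:chart}). Weakly unobstructed tori in the sense of~\cite{Tu} have charts.

\begin{theorem}\label{intro:torus}
Let $L$ be a Lagrangian torus with a chart whose potential is $W\in\Lambda_0[[x]]$, and give $L$ the bounding cochain at $x=0$. The localized mirror functor sends $L$ to a matrix factorization isomorphic over $\Lambda_0[[x]]$ to the Koszul factorization $K$ of $W-W(0)$. It is a quasi-isomorphism on all morphism complexes with source $L$. In particular the Fukaya algebra of $L$ is quasi-isomorphic to $\End(K)$ over the Novikov ring $\Lambda_0$.
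\end{theorem}

\paragraph{Section~\ref{sec:fibration}.} Consider a weakly unobstructed torus fibration over a small compact polytope $Q$, with potential $W$ on $Y_Q=\val^{-1}(Q)$. Let $\Fuk^{\mathsf{fib}}_\lambda$ be the category over $\Lambda$ of its fibers with potential value $\lambda$.

\begin{theorem}\label{intro:fibration}
The category $D^\pi\Fuk^{\mathsf{fib}}_\lambda$ is quasi-equivalent to the subcategory of $D^\pi\MF(Y_Q,W-\lambda)$ split generated by the Koszul factorizations at points. This subcategory is everything if and only if the critical points of $W$ with value $\lambda$ are isolated.
\end{theorem}

\noindent So Tu's expectation holds over the Novikov field, and his hypothesis is necessary. We use the rigid analytic mirror in place of the Dolbeault model of~\cite{Tu}. Over the ring $\Lambda_0$ generation fails, even for a circle with Morse potential (Proposition~\ref{prop:ring}).

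\paragraph{Section~\ref{sec:toric}.} Here we treat all Lagrangians in a toric manifold. Write $\Fuk_\lambda(X,\fb)$ for the Fukaya category of~\cite{AFOOO} over $\Lambda$, with bulk class $\fb$ and potential value $\lambda$.

\begin{theorem}\label{intro:toric}
Let $X$ be any compact toric symplectic manifold and $\fb\in H^{\mathrm{even}}(X;\Lambda_0)$ any bulk class, with potential $W_\fb$ on $Y$. For every $\lambda$ there is a quasi-equivalence
\[ D^\pi\Fuk_\lambda(X,\fb)\;\simeq\;D^\pi\MF(Y,W_\fb-\lambda).\]
It sends the fiber $L_p$ attached to a critical point $p$ to the Koszul factorization at $p$.
\end{theorem}

\begin{corollary}\label{intro:cor}
For objects $N,N'$ of $\Fuk_\lambda(X,\fb)$ we have $HF(N,N')\neq0$ if and only if there is a critical point $p$ of value $\lambda$ such that $HF(L_p,N)$ and $HF(L_p,N')$ are both nonzero.
\end{corollary}

\paragraph{Section~\ref{sec:unobs}.} The results of~\cite{Tu} on general fibrations assume weak unobstructedness. At isolated critical points this can be replaced by a condition on the smallest discs alone.

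\begin{theorem}\label{intro:unobs}
Let $L$ be a relatively spin Lagrangian torus in a closed symplectic manifold. Suppose that the nonconstant stable holomorphic discs of least area have Maslov index at least $2$. Suppose also that the Laurent polynomial counting those of index $2$ has an isolated critical point $\rho\in(\C^*)^n$, with Milnor number $\mu$. Then $(L,\rho)$ has a chart. The critical points of its potential in $\Lambda_+^n$ are isolated, and their Milnor numbers add up to $\mu$. In particular Theorem~\ref{intro:torus} applies, and $L$ is not displaceable.
\end{theorem}

\noindent Nothing is assumed about larger discs. An algebraic example shows that a condition on the order of the discs is needed. We do not describe the mirror of a torus that has no chart, and we do not remove the idempotent completions from Theorem~\ref{intro:toric}.

\paragraph{Appendix~\ref{app}.} We collect the facts on Koszul factorizations that are used. They are essentially due to Dyckerhoff~\cite{Dyck} and Orlov~\cite{Orlov}. We give proofs because some of our rings are not Noetherian.

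\paragraph{Notations and conventions.}
\begin{itemize}
\item $\Lambda$ is the universal Novikov field over $\C$. It is complete and algebraically closed, with valuation ring $\Lambda_0$ and maximal ideal $\Lambda_+$. A bar denotes reduction modulo $\Lambda_+$.
\item $A_\infty$ categories are $\Z/2$-graded and strictly unital, and may be curved. With $|a|'=|a|+1$ the relations are
\[\sum(-1)^{|a_1|'+\dots+|a_i|'}m(a_1,\dots,a_i,m(a_{i+1},\dots,a_j),a_{j+1},\dots,a_k)=0.\]
The unit satisfies $m_2(\bone,a)=a=(-1)^{|a|}m_2(a,\bone)$, and all other operations vanish on it.
\item We put $b\circ a=(-1)^{|a|}m_2(a,b)$. A dg category with differential $\partial$ becomes an $A_\infty$ category by this formula and $m_1(a)=(-1)^{|a|}\partial a$. Other conventions, as in~\cite{Tu}, replace $W-\lambda$ by its negative.
\item $\MF(R,w)$ is the dg category of finitely generated projective $\Z/2$-graded $R$-modules with an odd operator $D$ such that $D^2=w$. Its differential is $\partial\phi=D\phi-(-1)^{|\phi|}\phi D$. We write $\MF(Y,w)$ when $R=\cO(Y)$.
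\item $D^\pi$ denotes the $A_\infty$ category obtained by adding shifts, cones and direct summands.
\end{itemize}

\section{From tori to matrix factorizations}\label{sec:torus}

\paragraph{Fukaya algebras and charts.} Let $L$ be a relatively spin Lagrangian $n$-torus with a flat $\C^*$-bundle $\rho$. By~\cite{FOOObook,Fukaya} the module $A=H^*(L;\Lambda_0)$ is a curved $A_\infty$ algebra with the following properties: $A$ is finite free over $\Lambda_0$, $\bar m_1=0$, and $(\bar A,\circ)$ is an exterior algebra on $n$ odd generators. We call any such algebra \emph{of torus type}.

An odd element $b\in\Lambda_+A$ defines a deformed algebra $A^b$, again of torus type, by inserting $b$ in all possible ways. It is a weak bounding cochain of value $\lambda$ if $\sum_k m_k(b^{\otimes k})=\lambda\bone$.

\begin{definition}\label{def:chart}
Let $x=(x_1,\dots,x_n)$. A chart on $A$ is an odd element $\tau\in A[[x]]$ such that
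\begin{itemize}
\item[(1)] $\bar\tau\equiv\sum x_ie_i$ modulo $(x)^2$, where $e_1,\dots,e_n$ are free generators of the exterior algebra $\bar A$;
\item[(2)] $\sum_{k\ge0}m_k(\tau^{\otimes k})=W\bone$ for some $W\in\Lambda_0[[x]]$, called the potential.
\end{itemize}
\end{definition}

\noindent The sum converges because $\tau(0)\in\Lambda_+A$. The weak unobstructedness assumption of~\cite{Tu} says that $\sum x_ie_i$ is a chart, where the $e_i$ form a basis of $H^1(L;\Z)$.

Charts can be recentered. For $c\in\Lambda_+^n$ the element $\tau(c)$ is a weak bounding cochain of value $W(c)$, and we denote the resulting brane by $L_c$. Its algebra $A^{\tau(c)}$ has the chart $\tau(c+x)-\tau(c)$, which vanishes at $x=0$ and has potential $W(c+x)$.

Charts also pass from one model of the Fukaya algebra to another. Let $f$ be a unital filtered $A_\infty$ isomorphism between algebras of torus type. Then $\sum_kf_k(\tau^{\otimes k})$ is a chart with the same potential as $\tau$, since $\bar f_1$ is an isomorphism of algebras and $f_1(\bone)=\bone$.

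\paragraph{The mirror functor.} Let $\cC$ be an $A_\infty$ category over $\Lambda_0$ with finite free morphism spaces, in which every object has curvature $\lambda\bone$. Omitting $m_0$ makes $\cC$ an ordinary $A_\infty$ category. Fix an object $L$ such that $A=\cC(L,L)$ is of torus type and has a chart $\tau$ with $\tau(0)=0$. Put $R=\Lambda_0[[x]]$ and $w=W-\lambda$, so that $w(0)=0$.

For $a\in\cC(L,N_0)[[x]]$ and $a_i\in\cC(N_{i-1},N_i)$ define
\[ n_k(a,a_1,\dots,a_k)=\sum_{l\ge0}m_{l+k+1}(\tau^{\otimes l},a,a_1,\dots,a_k).\]
The sum converges $x$-adically. Set
\begin{gather*}
F(N)=\cC(L,N)[[x]],\qquad D(a)=(-1)^{|a|}n_0(a),\\
F_k(a_1,\dots,a_k)(a)=(-1)^{|a|}n_k(a,a_1,\dots,a_k).
\end{gather*}
This is the localized mirror functor of Cho, Hong and Lau~\cite{CHL1}, a formal version of the Koszul duality functor of~\cite{Tu}. We check it in our sign convention.

\begin{proposition}
These formulas define an $A_\infty$ functor $F:\cC\to\MF(R,w)$.
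\end{proposition}

\begin{proof}
Apply the $A_\infty$ relation to $(\tau^{\otimes l},a,a_1,\dots,a_k)$ and sum over $l$. The terms whose inner operation involves only copies of $\tau$, or is a curvature term, contain a unit. They vanish unless $k=0$, and then they add up to
\[ m_2(W\bone,a)+(-1)^{|a|'}m_2(a,\lambda\bone)=wa .\]
Hence $n_0^2=-w$ and $D^2=w$. For $k\ge1$ we get
\begin{multline}\label{eq:module}
\sum_{j=0}^k n_{k-j}(n_j(a,a_1,\dots,a_j),a_{j+1},\dots,a_k)\\
=(-1)^{|a|}\sum_{0\le i<j\le k}(-1)^{|a_1|'+\dots+|a_i|'}\,n(a,a_1,\dots,a_i,m(a_{i+1},\dots,a_j),\dots,a_k).
\end{multline}
The right side is $\sum(-1)^{|a_1|'+\dots+|a_i|'}F(a_1,\dots,m(\dots),\dots,a_k)$ applied to $a$. The map $F_k(a_1,\dots,a_k)$ has parity $1+\sum|a_i|'$. It follows that $m_1(F_k(a_1,\dots,a_k))$ applied to $a$ is the sum of the terms $j=0$ and $j=k$ on the left. For $0<j<k$, the $j$-th term is $m_2(F_j(a_1,\dots,a_j),F_{k-j}(a_{j+1},\dots,a_k))$ applied to $a$. Thus \eqref{eq:module} is the functor equation.
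\end{proof}

\paragraph{The mirror of $L$.} Write $w=\sum x_iw_i$ by assigning each monomial of $w$ to the first variable that divides it. The Koszul factorization of $w$ is
\[ K=R\otimes\textstyle\bigwedge(\theta_1,\dots,\theta_n),\qquad \delta=\sum_i x_i\,\theta_i\wedge+\sum_iw_i\,\iota_i ,\]
where $\iota_i$ is the contraction dual to $\theta_i$. The following is the precise form of Theorem~\ref{intro:torus}.

\begin{theorem}\label{thm:torus}
There is a closed even isomorphism $\phi:K\to F(L)$. For every object $N$ the map
\[ F_1:\cC(L,N)\to\Hom(F(L),F(N))\]
is a quasi-isomorphism. Both statements remain true after extending scalars from $\Lambda_0$ to $\Lambda$ in $\cC$, and from $\Lambda_0[[x]]$ to $\Lambda[[x]]$ in the target.
\end{theorem}

\begin{proof}
By unitality $D(\bone)=m_2(\tau,\bone)=-\tau$, so $\bone$ is a cocycle of $F(L)/(x)$. By Lemma~\ref{lem:ev} there is a closed even morphism $\phi:K\to F(L)$ with $\phi(1)\equiv\bone$ modulo $(x)$.

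Reduce modulo $\Lambda_+$. We have $\bar m_1=0$ and $\bar m_2(\bar\tau,\bar\tau)=-\bar\tau\circ\bar\tau=0$. Hence $\bar w\in(x)^3$ and $\bar w_i\in(x)^2$. Modulo $(x)^2$ we therefore have
\[ \bar\delta(z)\equiv\sum_i x_i\,\theta_i\wedge z,\qquad \bar D(a)\equiv(-1)^{|a|}\bar m_2(\bar\tau,a)\equiv-\sum_ix_i\,e_i\circ a .\]
Let $\phi_0$ be the constant term of $\bar\phi$. Comparing the coefficients of $x_i$ in $\bar\phi\bar\delta=\bar D\bar\phi$ gives $\phi_0(\theta_i\wedge z)=-e_i\circ\phi_0(z)$. Since $\phi_0(1)=\bone$, we obtain
\[\phi_0(\theta_{i_1}\wedge\dots\wedge\theta_{i_r})=(-1)^r e_{i_1}\circ\dots\circ e_{i_r}.\]
So $\phi_0$ is bijective. The ring $R$ is local with residue field $\C$, and $\phi$ is a map of finite free modules. Hence $\phi$ is an isomorphism.

By Lemma~\ref{lem:ev}, transported through $\phi$, the map
\[\Hom(F(L),F(N))\to F(N)/(x)=\cC(L,N),\qquad\psi\mapsto\psi(\bone)\bmod(x),\]
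is a quasi-isomorphism. Unitality gives $F_1(a)(\bone)=m_2(\bone,a)=a$. Thus $F_1$ is a right inverse of a quasi-isomorphism, and so it is one itself. After extension of scalars $\phi$ is still an isomorphism, and the same argument applies.
\end{proof}

\remark Smith~\cite{Smith} also identifies $F(L)$ with a Koszul factorization. He works over any ground ring, under the assumption that the corrections lower the degree. Above, the fact that $R$ is local takes the place of that assumption. In particular the hypotheses on Maslov indices and on $W$ in~\cite[Theorem 1.5]{Tu} are not needed in the present setting.

\begin{corollary}\label{cor:orth}
If $c\neq c'$ in $\Lambda_+^n$ and $W(c)=W(c')$, then $HF(L_c,L_{c'};\Lambda)=0$.
\end{corollary}

\begin{proof}
Recenter so that $c'=0$. The Floer differential $a\mapsto\sum_l m_{l+1}(\tau(c)^{\otimes l},a)$ is, up to sign, the value of $D$ on $F(L)$ at $x=c$. By the theorem we may replace $F(L)$ by $K$. There $\delta\iota_i+\iota_i\delta=x_i$, and some $c_i$ is invertible in $\Lambda$.
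\end{proof}

\section{Mirror symmetry for torus fibrations}\label{sec:fibration}

\paragraph{The mirror space.} Let $Q\subset\R^n$ be a compact convex polytope with rational normals and nonempty interior, or the interior of such a polytope. Put $Y_Q=\val^{-1}(Q)\subset(\Lambda^*)^n$, with coordinates $y_1,\dots,y_n$. This space is affinoid in the first case and quasi-Stein in the second. In both cases taking global sections is exact on coherent sheaves~\cite{Kiehl}. Every point $p$ of $Y_Q$ can be written uniquely as
\[ p_i=T^{u_i}\rho_i\exp(c_i),\qquad u\in Q,\quad\rho\in(\C^*)^n,\quad c\in\Lambda_+^n.\]

Let $\{L_u\}_{u\in Q}$ be the fibers of a Lagrangian torus fibration, with $u$ the action coordinate.

\begin{definition}\label{def:family}
The fibration is weakly unobstructed with potential $W\in\cO(Y_Q)$ if, for all $(u,\rho)$, the Fukaya algebra of $(L_u,\rho)$ has a chart with potential $W(T^u\rho\exp x)$.
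\end{definition}

\noindent For small $Q$ this follows from the assumption of~\cite{Tu}, by the divisor axiom and the convergence theorem of Fukaya~\cite{Fukaya}.

A point $p=(u,\rho,c)$ determines the brane $L_p=(L_u,\rho,\tau(c))$. It has a recentered chart with potential $W_p(x)=W(p\exp x)$. The category $\Fuk^{\mathsf{fib}}_\lambda$ consists of the $L_p$ with $W(p)=\lambda$, with coefficients in $\Lambda$.

\begin{lemma}\label{lem:orth}
Distinct objects $L_p$, $L_q$ of $\Fuk^{\mathsf{fib}}_\lambda$ have zero Floer cohomology.
\end{lemma}

\begin{proof}
Distinct fibers are disjoint. For one fiber with two different bundles, the canonical model of the Floer complex is the cohomology of a torus with coefficients in a nontrivial rank one local system, which is zero. The remaining case is Corollary~\ref{cor:orth}.
\end{proof}

\paragraph{Fibers and points.} For $W(p)=\lambda$ let $K_p\in\MF(Y_Q,W-\lambda)$ be a Koszul factorization for the sequence $y-p$. Let $\MF^\fin$ denote the full subcategory of factorizations whose endomorphism complex has finite dimensional cohomology. By Proposition~\ref{prop:gen} this is the thick subcategory generated by the $K_p$.

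Expansion at $p$, by $y=p\exp x$, is a homomorphism $\cO(Y_Q)\to\Lambda[[x]]$. Write $\widehat M_p$ for the base change of a factorization $M$.

\begin{lemma}\label{lem:complete}
The factorization $\widehat{(K_p)}_p$ is homotopy equivalent to the Koszul factorization $K$ of $W_p-\lambda$. Base change is a quasi-isomorphism on $\End(K_p)$. For $q\neq p$ the complex $\Hom(K_p,K_q)$ is acyclic and $\widehat{(K_q)}_p$ is contractible.
\end{lemma}

\begin{proof}
The sequences $y-p$ and $x$ generate the same ideal of $\Lambda[[x]]$, so the first claim follows from Lemma~\ref{lem:ev}. The same lemma identifies $\Hom(K_p,M)$ with the fiber of $M$ at $p$, which is unchanged by completion at $p$. For $q\ne p$ some $y_i-q_i$ is a unit at $p$, and it is null-homotopic on $K_q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:fibration}]
Compare the families $\{L_p\}$ and $\{K_p\}$. Each consists of pairwise orthogonal objects, by Lemmas~\ref{lem:orth} and~\ref{lem:complete}. An $A_\infty$ category with this property is quasi-equivalent to the disjoint union of its endomorphism algebras. By Theorem~\ref{thm:torus} and Lemma~\ref{lem:complete}, the endomorphism algebras of $L_p$ and of $K_p$ are both quasi-isomorphic to $\End(K)$. Therefore
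\[ D^\pi\Fuk^{\mathsf{fib}}_\lambda\simeq D^\pi\MF^\fin(Y_Q,W-\lambda).\]
As $Y_Q$ is affinoid, the critical points of value $\lambda$ are isolated exactly when there are finitely many. By Lemmas~\ref{lem:isolated} and~\ref{lem:nonisolated} this happens exactly when $\MF^\fin=\MF$.
\end{proof}

\paragraph{Failure over the Novikov ring.} Theorem~\ref{thm:torus} holds over $\Lambda_0$, but generation does not. Return to the notation of Section~\ref{sec:torus}, and suppose that $w\in T^a\Lambda_0[[x]]$ for some $a>0$. This holds for every toric fiber, for instance the equator in the introduction.

\begin{proposition}\label{prop:ring}
The factorization $w=T^{a/2}\cdot(T^{-a/2}w)$ is not in the thick subcategory of $\MF(\Lambda_0[[x]],w)$ generated by the objects $F(L_c)$ with $W(c)=\lambda$.
\end{proposition}

\begin{proof}
Reduction modulo $\Lambda_+$ is an exact functor to $\Z/2$-graded complexes over $\C[[x]]$. Since $\tau(c)\in\Lambda_+A$, each $F(L_c)$ has the same reduction as $F(L)\cong K$. This is the Koszul complex of $x$, whose cohomology is one dimensional. So every object of the thick subcategory reduces to a complex with finite dimensional cohomology. The given factorization reduces to $\C[[x]]^2$ with zero differential.
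\end{proof}

\section{Homological mirror symmetry on toric manifolds}\label{sec:toric}

\paragraph{The geometric input.} Let $X$ be a compact toric manifold with moment polytope $P$, and put $Y=Y_{\Int P}$. Fix a bulk class $\fb\in H^{\mathrm{even}}(X;\Lambda_0)$ and take the trivial background class.

To a finite collection of Lagrangians with flat bundles and weak bounding cochains, \cite[Theorem 1.1]{AFOOO} associates a strictly unital $A_\infty$ category over $\Lambda_0$ with finite free morphism spaces. Let $\cC$ be its part of potential value $\lambda$, and put $\Fuk_\lambda(X,\fb)=\cC\otimes\Lambda$. We allow any such collection which contains the branes $L_p$ of part (c) below. We use three known results.

\begin{theorem}\label{thm:input}
\begin{itemize}
\item[(a)] \emph{(\cite{FOOObulk}, \cite[Section 1.3]{FOOOmirror})} The Fukaya algebras of the fibers over $\Int P$, deformed by $\fb$, are of torus type. The fibration is weakly unobstructed, with a potential $W_\fb\in\cO(Y)$.
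\item[(b)] \emph{(\cite[Theorems 1.1.1 and 1.1.3]{FOOOmirror})} The function $W_\fb$ has finitely many critical points on $Y$.
\item[(c)] \emph{(\cite[Theorems 1.8 and 1.20]{AFOOO})} The branes $L_p$, where $p$ runs over the critical points with $W_\fb(p)=\lambda$, split generate $\Fuk_\lambda(X,\fb)$.
\end{itemize}
\end{theorem}

\noindent Part (a) is proved with torus-equivariant perturbations, for which the chart is $\sum x_ie_i$. As noted in Section~\ref{sec:torus}, a chart and its potential carry over to any other model of the Fukaya algebra. In particular each $L_p$ has a chart in $\cC$.

\paragraph{The equivalence.} Let $Z$ be the finite set of critical points of value $\lambda$. For $p\in Z$, the chart of $L_p$ defines a functor $F_p$ on $\cC$ as in Section~\ref{sec:torus}. We extend its scalars to $\Lambda[[x]]$.

\begin{theorem}\label{thm:toric}
Both functors
\[\Fuk_\lambda(X,\fb)\xrightarrow{\ (F_p)\ }\prod_{p\in Z}\MF(\Lambda[[x]],W_p-\lambda)\xleftarrow{\ M\mapsto(\widehat M_p)\ }\MF(Y,W_\fb-\lambda)\]
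are cohomologically fully faithful, and their images split generate.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:input}(b) and Lemma~\ref{lem:isolated}, all factorizations in the middle and on the right lie in $\MF^\fin$. Let $K^{(p)}$ be the object of the product with the Koszul factorization in position $p$ and zero elsewhere. By Proposition~\ref{prop:gen} the $K^{(p)}$ split generate the product.

Consider the left functor. For $q\neq p$ the fiber of $F_q(L_p)$ at $x=0$ is the Floer complex of $(L_q,L_p)$, which is acyclic by Lemma~\ref{lem:orth}. So $F_q(L_p)$ is contractible, by Proposition~\ref{prop:gen}. Together with Theorem~\ref{thm:torus}, this shows that $L_p$ is sent to an object equivalent to $K^{(p)}$. It also shows that the functor is a quasi-isomorphism on morphisms from $L_p$ to any object. Extend the functor to $D^\pi$. The objects that can replace $L_p$ in the last statement are closed under shifts, cones and summands. By Theorem~\ref{thm:input}(c) they include all objects.

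The right category is split generated by the $K_p$. If $p$ is not critical then $K_p$ is contractible, by Lemma~\ref{lem:isolated}. So the $K_p$ with $p\in Z$ suffice. By Lemma~\ref{lem:complete} the right functor sends $K_p$ to an object equivalent to $K^{(p)}$, and it is fully faithful on these generators.
\end{proof}

\noindent Applying $D^\pi$ proves Theorem~\ref{intro:toric}.

\begin{proof}[Proof of Corollary~\ref{intro:cor}]
Put $M=F_p(N)$ and $M'=F_p(N')$. Their fibers at $x=0$ have cohomology $HF(L_p,N)$ and $HF(L_p,N')$. By Theorem~\ref{thm:toric} it suffices to show that $\Hom(M,M')$ is acyclic if and only if one of the two fibers is acyclic.

If a fiber is acyclic, the corresponding factorization is contractible by Proposition~\ref{prop:gen}. Conversely, suppose that $\Hom(M,M')$ is acyclic and the fiber of $M$ is not. By Lemma~\ref{lem:tensor}, $K$ lies in the thick subcategory generated by $M$. Then $\Hom(K,M')$ is acyclic, and by Lemma~\ref{lem:ev} so is the fiber of $M'$.
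\end{proof}

\paragraph{An example: the Hori--Vafa potential.} Write $P=\{u:\langle v_j,u\rangle\ge\kappa_j\}$, with $v_j$ the primitive inward normals. By the versality theorem of~\cite{FOOOmirror} (see Remark 1.1.2 there), some bulk class $\fb$ has potential
\[\sum_jT^{-\kappa_j}y^{v_j}\]
up to a change of coordinates on $Y$. So for every $X$, the matrix factorizations of this Laurent polynomial on $Y$ form a bulk deformed Fukaya category of $X$.

For instance, let $X$ be the product of the Hirzebruch surface $F_3$ with the monotone toric fourfold of Ostrover and Tyomkin~\cite{OT}, whose quantum cohomology is not semisimple. Then $c_1(X)$ is not nef and the potential has degenerate critical points. Neither the Fano results nor the Clifford algebra computation apply to it.

\section{Weak unobstructedness}\label{sec:unobs}

\paragraph{Constructing a chart.} Let $E$ be the exterior algebra over $\C$ on $e_1,\dots,e_n$. Suppose that $A=E\otimes\Lambda_0$ has operations
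\[ m_k=m_k^E+\sum_{j\ge1}T^{a_j}m_{k,j},\qquad 0<a=a_1<a_2<\cdots\to\infty .\]
Here $m_2^E$ is the product of $E$, $m^E_k=0$ for $k\ne2$, and the $m_{k,j}$ are operations on $E$. Put $\tau_0=\sum x_ie_i$.

\begin{theorem}\label{thm:unobs}
Suppose that $\sum_km_{k,1}(\tau_0^{\otimes k})=W_0\bone$, where $W_0\in\C[[x]]$ has an isolated critical point at $0$ with Milnor number $\mu$. Then $A$ has a chart whose potential is $W=T^aW_0+(\text{higher powers of }T)$. The critical points of $W$ in $\Lambda_+^n$ are isolated, and their Milnor numbers add up to $\mu$.
\end{theorem}

\noindent We remove the obstructions using the exactness of the Koszul complex of $dW_0$. Seidel~\cite{Seidel} used this device to simplify Maurer--Cartan elements in polyvector fields.

\begin{proof}
Let $G\subset\R_{\ge0}$ be the monoid generated by $a$ and the numbers $a_j-a$. It has finitely many elements below any bound. We consider elements
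\[\tau=\tau_0+\sum_{\nu\in G,\ \nu>0}T^\nu\tau_\nu,\qquad\tau_\nu\in E^{\mathrm{odd}}[[x]],\]
and the operations $m^\tau_k$ obtained by inserting $\tau$. Since $E$ is graded commutative, $m^E$ contributes nothing to $m_0^\tau$ or $m_1^\tau$. Hence
\[ m_0^\tau=\sum_jT^{a_j}\sum_km_{k,j}(\tau^{\otimes k}),\qquad m_1^\tau=T^ad+(\text{higher powers of }T),\]
where $d(z)=\sum_{r,s}m_{r+s+1,1}(\tau_0^{\otimes r},z,\tau_0^{\otimes s})$ is independent of the $\tau_\nu$.

We first identify $d$. Both $m_0^\tau$ and $m_3^\tau$ are divisible by $T^a$, and $m_2^\tau\equiv m_2^E$ modulo $T^a$. So the coefficient of $T^a$ in the $A_\infty$ relation with two inputs says that $z\mapsto(-1)^{|z|}d(z)$ is an odd $\C[[x]]$-linear derivation of $E[[x]]$. Differentiating the hypothesis with respect to $x_i$ gives $d(e_i)=(\partial W_0/\partial x_i)\bone$. Thus $d$ is, up to signs, the Koszul differential of the partial derivatives of $W_0$. These form a regular sequence, so $d$ is exact in positive exterior degrees.

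Now write $m_0^\tau=W_\tau\bone+O_\tau$, with $O_\tau$ in positive even exterior degrees. The exponents of $T$ in $O_\tau$ lie in $a+G$, and by hypothesis they exceed $a$. The $A_\infty$ relation with no inputs is $m_1^\tau(m_0^\tau)=0$. As $m_1^\tau(\bone)=0$, we get $m_1^\tau(O_\tau)=0$. If $T^\nu o$ is the leading term of $O_\tau$, it follows that $do=0$. So $o=d\eta$ for some odd $\eta$.

Replace $\tau$ by $\tau-T^{\nu-a}\eta$. This changes $m_0^\tau$ by $-T^\nu o$ plus higher powers of $T$, so it raises the leading exponent of $O_\tau$. Starting from $\tau_0$ and repeating, the exponents tend to infinity. The limit is a chart with potential of the stated form.

It remains to count the critical points. Let $S\subset\Lambda_0[[x]]$ be the ring of series $\sum f_\nu T^\nu$ with $f_\nu\in\C[[x]]$ and $\nu\to\infty$. Put $J=S/(T^{-a}\partial W/\partial x_i)_{i}$. Choose a $\C$-linear contraction of the Koszul complex of $dW_0$ onto its homology, which is $\C^\mu$ in degree zero. The Koszul complex of $T^{-a}dW$ over $S$ is a perturbation of it by terms divisible by a positive power of $T$. By the perturbation lemma, $J$ is free of rank $\mu$ over $\Lambda_0$.

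Each $x_i$ is nilpotent on $\bar J$, so its eigenvalues on $J\otimes\Lambda$ lie in $\Lambda_+$. For $c\in\Lambda_+^n$, translation by $c$ is an automorphism of $S$, and therefore
\[ (J\otimes\Lambda)/(x-c)^N=\Lambda[[x-c]]\big/\big((\partial W/\partial x_i)_i+(x-c)^N\big)\]
for all $N$. For large $N$ the left side is the local factor of $J\otimes\Lambda$ at $c$, or zero if there is none. By Nakayama's lemma the local factors of $J\otimes\Lambda$ are thus exactly the Milnor algebras of the critical points of $W$ in $\Lambda_+^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:unobs}]
Take the canonical model of~\cite{Fukaya} for a flat metric on $L$. Harmonic forms are then closed under the wedge product, so the operations have the form above, with $a$ the least area. The divisor axiom~\cite[Lemmas 13.1 and 13.2]{Fukaya} gives
\[\sum_km_{k,1}(\tau_0^{\otimes k})=\sum_{\omega(\beta)=a}\rho(\partial\beta)\exp\langle\partial\beta,\tau_0\rangle\,m_{0,\beta}.\]
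The class $m_{0,\beta}\in H^*(L;\C)$ has degree $2$ minus the Maslov index of $\beta$. Hence only classes of index $2$ contribute, and the sum is $W_0\bone$, where $W_0$ is the expansion at $\rho$ of the given Laurent polynomial. So Theorem~\ref{thm:unobs} applies.

At a critical point $c$, Theorem~\ref{thm:torus} identifies the Floer complex of $L_c$ with the fiber of $K$, whose differential vanishes. Thus $HF(L_c,L_c;\Lambda)\neq0$, and $L$ is not displaceable~\cite{FOOObook}.
\end{proof}

\paragraph{An example: the order of the terms matters.} It is not enough that the scalar part of $\sum m_k(\tau_0^{\otimes k})$ has an isolated critical point. Let $A$ be the Clifford algebra over $\Lambda_0$ on $e_1,e_2,e_3$, with $e_ie_j+e_je_i=2\delta_{ij}T^a$. The element $\Gamma=e_1e_2e_3$ commutes with each $e_i$, and $\Gamma^2=-T^{3a}$. For $a'>0$ put $s=T^{a'-a}$ and $\partial=[s\Gamma,-]$, the graded commutator. Then $\partial e_1=2T^{a'}e_2e_3$, and cyclically. So $A$ is a dg algebra of torus type, and
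\[\sum_km_k(\tau_0^{\otimes k})=-T^a(x_1^2+x_2^2+x_3^2)\bone-2T^{a'}(x_1e_2e_3+x_2e_3e_1+x_3e_1e_2).\]
If $a'>a$, Theorem~\ref{thm:unobs} applies.

Suppose instead that $a'<a$. An odd element $b=v+t\Gamma$, with $v$ in the span of the $e_i$ and $t\in\Lambda_+$, is a weak bounding cochain exactly when $(s\Gamma+b)^2$ is a scalar. The non-scalar part of this square is $2(s+t)\Gamma v$, and $s+t\neq0$. Hence $v=0$. The deformed differential $[(s+t)\Gamma,-]$ then sends $\Gamma$ to a nonzero scalar. So every weak bounding cochain has zero cohomology over $\Lambda$, although the scalar part has a nondegenerate critical point and hence a nonzero category of matrix factorizations. We do not claim that this algebra comes from a Lagrangian.

\appendix

\section{Koszul factorizations}\label{app}

\paragraph{Morphisms from a Koszul factorization.} Let $R$ be a commutative ring and $z=(z_1,\dots,z_n)$ a sequence whose Koszul complex resolves $R/(z)$. For $w=\sum z_iw_i$ put $K=R\otimes\bigwedge(\theta_1,\dots,\theta_n)$, with $\delta=\delta_++\delta_-$, where $\delta_+=\sum z_i\theta_i\wedge$ and $\delta_-=\sum w_i\iota_i$. Then $\delta^2=w$.

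\begin{lemma}\label{lem:ev}
For every $M\in\MF(R,w)$ the map
\[\ev:\Hom(K,M)\to M/(z)M,\qquad \psi\mapsto\psi(1),\]
is a surjective quasi-isomorphism. In particular every cocycle lifts to a cocycle, and up to homotopy equivalence $K$ depends only on $w$ and the ideal $(z)$.
\end{lemma}

\begin{proof}
The map is surjective, and it is a chain map because $\delta(1)\in(z)K$. Grade its kernel by placing $(z)M$ in degree $0$ and $\Hom(\bigwedge^j,M)$ in degree $j$ for $1\le j\le n$. The part $\partial_0$ of $\partial$ given by composition with $\delta_+$ lowers $j$ by one. It is exact, being up to signs the augmented Koszul resolution of the projective module $M$. The other parts of $\partial$ do not lower $j$.

Let $\psi$ be a cocycle in the kernel, with lowest component $\psi_j$. Then $\partial_0\psi_j=0$, so $\psi_j=\partial_0\chi$ with $\chi$ of degree $j+1$. The cocycle $\psi-\partial\chi$ has only components of degree greater than $j$. After at most $n+1$ such steps we reach zero, so the kernel is acyclic. The last assertion follows from Yoneda's lemma in the homotopy category.
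\end{proof}

\paragraph{Generation.} From now on $R$ is either $\cO(Y_Q)$ with coordinates $y$, or $\Lambda[[x]]$ with $y=x$. Let $c\in\Lambda^n$. If $c$ is a point of the space, the Koszul complex of $y-c$ resolves $R/(y-c)=\Lambda$. Otherwise $y-c$ generates the unit ideal. For $Y_Q$ both facts follow from the exactness of global sections.

Fix $w\in R$. At a point $c$ with $w(c)=0$ let $K_c$ be a Koszul factorization for $y-c$, and write $M|_c=M/(y-c)M$. For any sequence $f$ let $\Kos(f)$ be its Koszul complex, with differential $\sum f_i\theta_i\wedge$. Tensoring with $\Kos(f)$ is, up to shift, taking iterated cones of the $f_i$.

\begin{lemma}\label{lem:tensor}
Let $M\in\MF(R,w)$. If $c$ is a point with $w(c)=0$, then $\Kos(y-c)\otimes M$ is homotopy equivalent to $H(M|_c)\otimes_\Lambda K_c$. For all other $c\in\Lambda^n$ it is contractible.
\end{lemma}

\begin{proof}
In the first case apply Lemma~\ref{lem:ev} to $\Hom(M,N)$, a factorization of $0$. This gives a quasi-isomorphism, natural in $N$,
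\[\Hom(\Kos(y-c)\otimes M,N)=\Hom(\Kos(y-c),\Hom(M,N))\to\Hom_\Lambda(M|_c,N|_c).\]
The cohomology of the right side is $\Hom_\Lambda(H(M|_c),H(N|_c))$. By Lemma~\ref{lem:ev} this functor of $N$ is also represented by $H(M|_c)\otimes K_c$, and Yoneda's lemma applies.

In the second case $w$ and the $y_i-c_i$ generate the unit ideal. They are all null-homotopic on the tensor product, with homotopies $D/2$ and $\iota_i$.
\end{proof}

\begin{proposition}\label{prop:gen}
An object $M$ lies in $\MF^\fin(R,w)$ if and only if it lies in the thick subcategory generated by the $K_c$. If such an $M$ has $H(M|_c)=0$ at all zeros $c$ of $w$, it is contractible.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:ev} all complexes $\Hom(K_c,N)$ have finite dimensional cohomology. So the thick subcategory is contained in $\MF^\fin$.

Conversely let $M\in\MF^\fin$. For each $i$ there is a nonzero polynomial $f_i(y_i)$ which is null-homotopic on $M$. Then $\Kos(f_i)\otimes M\simeq M\oplus M[1]$, so $M$ is a summand of $\Kos(f_1,\dots,f_n)\otimes M$. Factor the $f_i$ into linear factors. By the octahedral axiom, this object is an iterated extension of objects $\Kos(y-c)\otimes M$. Both claims now follow from Lemma~\ref{lem:tensor}.
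\end{proof}

\paragraph{Isolated and non-isolated singularities.} Let $Z$ be the locus $w=dw=0$.

\begin{lemma}\label{lem:isolated}
The functions $w$ and $\partial w/\partial y_i$ are null-homotopic on every $M\in\MF(R,w)$. Hence $K_c$ is contractible for $c\notin Z$. If $Z$ is finite, then $\MF^\fin=\MF$.
\end{lemma}

\noindent For $R=\Lambda[[x]]$, finiteness of $Z$ means that $R/(w,\partial w/\partial x_i)$ is finite dimensional.

\begin{proof}
A homotopy for $w$ is $D/2$. Choose a connection $\nabla$ on $M$. Then $h_i=\nabla_iD-D\nabla_i$ is $R$-linear and $Dh_i+h_iD=\partial w/\partial y_i$. For $c\notin Z$ these functions and $y-c$ generate the unit ideal, and all are null-homotopic on $K_c$.

For $R=\Lambda[[x]]$ the cohomology of $\End(M)$ is a finitely generated module over $R/(w,\partial w/\partial x_i)$. For $Y_Q$ it is the space of sections of a coherent sheaf supported on $Z$. In both cases it is finite dimensional when $Z$ is finite.
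\end{proof}

\begin{lemma}\label{lem:nonisolated}
If $Q$ is compact and $Z\subset Y_Q$ is infinite, then $\MF^\fin\neq\MF$.
\end{lemma}

\begin{proof}
The affinoid algebra $R$ is a regular domain of dimension $n$, and it is excellent and Jacobson. If $w=0$, take $M=R$. Otherwise let $\fp$ be a non-maximal prime containing $w$ and its partial derivatives. The ring $R/(w)$ is singular at all closed points of $V(\fp)$. Its singular locus is closed, so it is singular at $\fp$.

An $n$-th syzygy of $R/\fp$ over $R/(w)$ has projective dimension at most one over $R$. It is therefore the cokernel of a matrix factorization $M$~\cite{Eis}. This syzygy is not free at $\fp$, because the residue field of a singular local ring has infinite projective dimension. So $M_\fp$ is not contractible, and $\fp$ lies in the support of the cohomology of $\End(M)$. That cohomology is therefore infinite dimensional.
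\end{proof}

\end{document}
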